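\documentclass[11pt,reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\inp}[2]{\langle #1,#2\rangle}
\newcommand{\dto}{\stackrel{d}{\to}}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\begin{document}

\title[Empirical Wasserstein barycenters]{Sharp rates and limit distributions for empirical Wasserstein barycenters}
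\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Wasserstein barycenter is the standard notion of mean for a random probability measure. Agueh and Carlier conjectured that the barycenter of $n$ independent observations obeys a central limit theorem in the tangent space of the Wasserstein space, which would force the rate $n^{-1/2}$ in $\W_2$. We disprove this in every dimension $d\ge2$: the rate can be $n^{-1/4}$ even if the observations are drawn from finitely many smooth positive densities on a ball. We then show that root-$n$ behavior is restored when the error is measured in a dual Sobolev norm. For observations on a ball that have a bounded density with positive probability, the excess risk is $O(n^{-1})$ and the error in $\W_p$ is $O(n^{-1/(2p)})$ for all $1\le p<\infty$. For $d\ge2$, no estimator improves on these exponents. Under a connectedness condition, the empirical barycenter is asymptotically linear, with a Gaussian limit in a dual Sobolev space, exactly when the population barycenter is pathwise differentiable. This is the case for almost every reweighting of the population. No smoothness or strong convexity of transport potentials is assumed.
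\end{abstract}

\keywords{Central limit theorem, dual Sobolev space, functional delta method, strong convexity, Wasserstein barycenter}
\subjclass{60F05, 62G20, and 49Q22}

\maketitle

\section{Introduction}

\subsection{Overview}
Let $\Omega$ be the closed unit ball of $\R^d$, let $\cP$ be the set of Borel probability measures on $\Omega$, and let $\W_p$ denote the $p$-Wasserstein distance. We call a Borel probability measure $P$ on $\cP$ a \emph{law}. A \emph{barycenter} $\mu_P$ of $P$ is a minimizer over $\rho\in\cP$ of
\begin{equation}\label{eq:F}
F_P(\rho)=\int_{\cP}F_\nu(\rho)\,dP(\nu),\qquad\text{where}\quad F_\nu(\rho)=\tfrac12\W_2^2(\rho,\nu).
\end{equation}
Barycenters were introduced in \cite{AC11}. They are widely used to average histograms, images, and other data that take the form of distributions; see \cite{PZ20}.

In practice one observes independent $\nu_1,\dots,\nu_n\sim P$ and estimates $\mu=\mu_P$ by a barycenter $\hat\mu_n$ of $P_n=n^{-1}\sum_i\delta_{\nu_i}$. This estimator is consistent when $\mu$ is unique \cite{LL17}, but for $d\ge2$ the size and distribution of its error are known only in special models. Agueh and Carlier \cite{AC17} conjectured that, for sufficiently regular observations, the optimal map $T_n$ from $\mu$ to $\hat\mu_n$ satisfies a central limit theorem (CLT):
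\begin{equation}\label{eq:AC}
\sqrt n\,(T_n-\mathrm{id})\ \text{ converges in distribution to a Gaussian element of } L^2(\mu;\R^d).
\end{equation}
Since $\|T_n-\mathrm{id}\|_{L^2(\mu)}=\W_2(\hat\mu_n,\mu)$, this would give the rate $n^{-1/2}$ in $\W_2$. The best bound we know of that does not presuppose regularity of the transport maps out of $\mu$ is $n^{-1/30}$ \cite{CDM24}.

We refute the conjecture, find the optimal rate, and prove a CLT of a different form. Our starting point is the method that Goldfeld, Kato, Nietert, and Rioux \cite{GKNR} developed for Gaussian-smoothed Wasserstein distances. They place differences of measures in a dual Sobolev space, prove Lipschitz continuity for its norm, use this to pass from G\^ateaux to Hadamard derivatives, and apply the delta method. They also identify the linearization of $\W_2$ at $\mu$ with the weighted norm of $\dot H^{-1,2}(\mu)$, so that \eqref{eq:AC} is formally a CLT in that space. We show that barycenters should instead be studied at the endpoint $\dot H^{-1,1}$ of this scale, where the weight disappears and the norm is $\W_1$.

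To state the results, set
\[
\alpha(\nu)=\frac{1}{d\,|\Omega|\,\|d\nu/dx\|_\infty}\in[0,1],\qquad \alpha(P)=\int\alpha(\nu)\,dP(\nu),
\]
with $\alpha(\nu)=0$ if $\nu$ has no bounded density. Thus $\alpha(P)>0$ means that an observation has a bounded density with positive probability. In that case the barycenter is unique. We call such a law \emph{regular} if its barycenter is pathwise differentiable, that is, if for each $v\in C^1(\Omega)$ there is a centered $\dot v\in L^2(P)$ with
\begin{equation}\label{eq:regular}
\frac{d}{dt}\int v\,d\mu_{(1+tg)P}\Big|_{t=0}=\int\dot v\,g\,dP\qquad\text{for all bounded $g$ with }\int g\,dP=0.
\end{equation}
The limit theorems, but not the rates, use the following condition. It holds for every finitely supported law.

\begin{assumption}\label{as:C}
For $P$-almost every $\nu$, either $P(\{\nu\})>0$, or $\supp\nu$ is the closure of a connected open subset of $\R^d$.
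\end{assumption}

\begin{theorem}[Main results]\label{thm:main}
Let $P$ be a law with $\alpha=\alpha(P)>0$.
\begin{enumerate}[(i)]
\item (Rates) For all $n\ge1$ and $1\le p<\infty$,
\[
\E F_P(\hat\mu_n)-F_P(\mu)\le\frac{12}{\alpha n},\qquad
\E\W_1^2(\hat\mu_n,\mu)\le\frac{24}{\alpha^2n},\qquad
\E\W_p(\hat\mu_n,\mu)\le\frac{5}{(\alpha^2n)^{1/(2p)}}.
\]
\item (CLT at regular laws) Under Assumption \ref{as:C}, $P$ is regular if and only if for each $v\in C^1(\Omega)$ there is a centered $\dot v\in L^2(P)$ with
\begin{equation}\label{eq:linear}
\sqrt n\int v\,d(\hat\mu_n-\mu)=\frac1{\sqrt n}\sum_{i=1}^n\dot v(\nu_i)+o_{\Prob}(1).
\end{equation}
In that case $\dot v$ is the function in \eqref{eq:regular}, and $\sqrt n(\hat\mu_n-\mu)\dto G$ in $H^{-s}(\R^d)$ for every $s>1+d/2$, where $G$ is centered Gaussian with $\E[G(v)G(w)]=\int\dot v\dot w\,dP$.
\item (Almost every law is regular) Let Assumption \ref{as:C} hold, and let $U$ be a centered Gaussian element of $C(\cP)$ with full support. For almost every realization $u$ of $U$, the law $P^u\propto e^uP$ is regular, and with $P^u$ in place of $P$,
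\begin{equation}\label{eq:W1limit}
\sqrt n\,\W_1(\hat\mu_n,\mu)\dto\sup_{v\in C^1(\Omega):\,\|\nabla v\|_\infty\le1}G(v)<\infty.
\end{equation}
If $P$ has finite support, the same holds for Lebesgue almost every choice of weights.
\item (Failure of the conjecture) For every $d\ge2$, there is a finitely supported law $P$, all of whose atoms have $C^\infty$ and strictly positive densities on $\Omega$, such that
\[
\lim_{c\downarrow0}\limsup_{n\to\infty}\Prob\big(\W_p(\hat\mu_n,\mu)\le c\,n^{-1/(2p)}\big)=0\qquad\text{for all }1\le p<\infty.
\]
In particular, $\sqrt n\,\W_2(\hat\mu_n,\mu)\to\infty$ in probability, and \eqref{eq:AC} fails.
\end{enumerate}
\end{theorem}

Parts (i) and (iv) identify the worst-case rate in every $\W_p$, and Corollary \ref{cor:minimax} shows that no other estimator does better. The exceptional set in Part (iii) can be nonempty (Example \ref{ex:kink}).

The positive results rest on one inequality: $F_\nu$ is $\alpha(\nu)$-strongly convex along line segments for the norm of $\dot H^{-1,1}$ (Proposition \ref{prop:comparison}). This makes $P\mapsto\mu_P$ Lipschitz from total variation to $\dot H^{-1,1}$. As $P_n$ need not approach $P$ in total variation, the delta method cannot be applied directly. We first show that, to leading order, $\hat\mu_n$ depends on the sample only through its frequencies in a fine partition of $\cP$.

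The counterexample is a barycenter whose support has two separated parts, with masses that depend on the weights of the law. Sampling then moves mass of order $n^{-1/2}$ across a fixed distance.

\subsection{Literature review}
When $d=1$, barycenters are averages of quantile functions and the CLT in Hilbert space applies. Agueh and Carlier \cite{AC17} verified their conjecture in this and a few other special cases, including laws on finitely many Gaussians. The Gaussian case was developed further in \cite{KSS21}. Carlier, Eichinger, and Kroshnin \cite{CEK21} proved a CLT after adding an entropy penalty to \eqref{eq:F}. The penalty changes the estimand and makes its density positive, which excludes the phenomenon behind Part (iv).

For the unpenalized problem, Le Gouic, Paris, Rigollet, and Stromme \cite{LPRS23} obtained the rate $n^{-1/2}$ in $\W_2$ when the potentials from $\mu$ to the observations are $a$-strongly convex and $b$-smooth with $b-a<1$. Rates under variance inequalities and entropy bounds appear in \cite{ALP20}. Quadratic lower bounds for $F_\nu$ in terms of $\W_2$ are known when the potential is strongly convex \cite{CMRS20,MBNW24}. These hypotheses concern the unknown barycenter. Part (iv) shows that smoothness and positivity of the observations do not suffice for the rate $n^{-1/2}$ in $\W_2$.

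The closest work is that of Carlier, Delalande, and M\'erigot \cite{CDM24}, who also use the convexity of $F_\nu$ along line segments. They require a positive fraction of the observations to have densities bounded above and below on supports that satisfy perimeter and connectedness conditions. They obtain the convexity modulus $\W_2^6$, H\"older stability of barycenters, and the rate $n^{-1/30}$. We need only the upper bound on the density and obtain the modulus $\W_1^2\ge\W_2^4/4$.

Santambrogio and Wang \cite{SW16} showed that barycenters need not inherit convexity of the support. Our example shows that they need not inherit connectedness. It starts from measures carried by lines, as in the sliced barycenters of \cite{BRPP15}. Limit laws for transport costs under sampling of points form a separate subject; see the survey \cite{dBGLR25} and the recent results of \cite{FM26}.

\subsection{Organization}
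Section \ref{sec:background} reviews duality and states the convexity inequality. Section \ref{sec:limit} derives Parts (i)--(iii) of Theorem \ref{thm:main} from three propositions, and Section \ref{sec:failure} treats Part (iv). The longer arguments are gathered in Section \ref{sec:proofs}. Section \ref{sec:conclusion} lists open questions, and the Appendix proves two duality lemmas.

\subsection{Notation}
We write $\rho(f)=\int f\,d\rho$, $q(x)=|x|^2/2$, and $B_r=\{x:|x|\le r\}$. The volume of $\Omega$ is $|\Omega|$. The set $\cP$ carries the weak topology, in which it is compact and metrized by each $\W_p$. The function $\alpha$ is upper semicontinuous, hence Borel. For laws $P,Q$, the total mass of $|P-Q|$ is $\|P-Q\|$, and $\mathcal W_1(P,Q)$ is their $1$-Wasserstein distance for the ground metric $\W_1$. The space of bounded $P$-centered functions is $L_0^\infty(P)$. If $P_n$ has several barycenters, $\hat\mu_n$ is any measurable choice.

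We fix a countable symmetric set $\cV$ that is $C^1$-dense in $\{v\in C^1(\Omega):\|\nabla v\|_\infty\le1\}$. The supremum in \eqref{eq:W1limit} is taken over $\cV$, with $G$ regarded as a process indexed by $C^1(\Omega)$.

\section{Background}\label{sec:background}

\subsection{Wasserstein distances and duality}
For $\rho,\nu\in\cP$, $\W_p^p(\rho,\nu)$ is the minimum of $\int|x-y|^pd\pi$ over couplings $\pi$ of $\rho$ and $\nu$. As $\Omega$ has diameter $2$,
\begin{equation}\label{eq:WpW1}
\W_1\le\W_p\quad\text{and}\quad\W_p^p\le2^{p-1}\W_1.
\end{equation}
Let $\sC(\rho,\nu)=\max_\pi\int\inp xy\,d\pi$, so that $F_\nu(\rho)=\rho(q)+\nu(q)-\sC(\rho,\nu)$. For $\varphi\in C(\Omega)$ and $y\in\R^d$, put $\varphi^*(y)=\max_{x\in\Omega}\{\inp xy-\varphi(x)\}$. Kantorovich duality \cite[Theorem 5.10]{Vil09} states that
\begin{equation}\label{eq:duality}
\sC(\rho,\nu)=\min_{\varphi\in C(\Omega)}\big\{\rho(\varphi)+\nu(\varphi^*)\big\}.
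\end{equation}
A minimizer is called a \emph{potential from $\rho$ to $\nu$}. Potentials form a convex set, and for every potential $\varphi$ and every optimal coupling $\pi$,
\begin{equation}\label{eq:slack}
\varphi(x)+\varphi^*(y)=\inp xy\qquad\text{for all }(x,y)\in\supp\pi.
\end{equation}
Define the duality gap $\Gamma_\nu(\varphi,\rho)=\rho(\varphi)+\nu(\varphi^*)-\sC(\rho,\nu)\ge0$. It is jointly continuous in $(\nu,\varphi,\rho)$, and vanishes exactly when $\varphi$ is a potential from $\rho$ to $\nu$. If $\varphi$ is a potential from $\rho_0$ to $\nu$, then
\begin{equation}\label{eq:bregman}
F_\nu(\rho)-F_\nu(\rho_0)=(\rho-\rho_0)(q-\varphi)+\Gamma_\nu(\varphi,\rho),\qquad\rho\in\cP.
\end{equation}

Given $\nu$, set $\varphi^\circ(x)=\max_{y\in\supp\nu}\{\inp xy-\varphi^*(y)\}$ for $x\in\R^d$. This function is convex and $1$-Lipschitz. A function $\varphi$ on $\R^d$ is a \emph{reduced potential} if its restriction to $\Omega$ is a potential, $\varphi=\varphi^\circ$, and $\varphi(0)=0$.

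\begin{lemma}[Reduced potentials]\label{lem:reduced}
Let $\rho,\nu\in\cP$.
\begin{enumerate}[(i)]
\item If $\varphi$ is a potential from $\rho$ to $\nu$, then $\varphi^\circ\le\varphi$ on $\Omega$, with equality on $\supp\rho$, and $\varphi^\circ-\varphi^\circ(0)$ is a reduced potential.
\item If $\supp\nu$ is the closure of a connected open set, then the reduced potential from $\rho$ to $\nu$ is unique and is continuous in $\rho$ for locally uniform convergence.
\end{enumerate}
\end{lemma}

Using a reduced potential in \eqref{eq:bregman}, and then the symmetry of $\W_2$, gives
\begin{equation}\label{eq:lip}
|F_\nu(\rho)-F_{\nu'}(\rho')|\le2\W_1(\rho,\rho')+2\W_1(\nu,\nu').
\end{equation}

\subsection{Barycenters and their potentials}
Barycenters exist by compactness. We use the following form of their optimality condition; see \cite{AC11,CDM24} for closely related statements. The Appendix contains proofs of this lemma and the previous one.

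\begin{lemma}[Duality for barycenters]\label{lem:dual}
Let $\mu_Q$ be a barycenter of a law $Q$. There is a Borel family $(\varphi_\nu)_{\nu\in\cP}$ of convex $1$-Lipschitz functions on $\R^d$, vanishing at $0$, such that $\varphi_\nu$ is a reduced potential from $\mu_Q$ to $\nu$ for $Q$-almost every $\nu$, and every point of $\supp\mu_Q$ minimizes $q-\int\varphi_\nu\,dQ(\nu)$ over $\R^d$.
\end{lemma}

\subsection{$\W_2^2$ and the endpoint dual Sobolev norm}
For a finite signed measure $h$ on $\Omega$ with total mass zero, let
\[
\|h\|_{\dot H^{-1,1}}=\sup\{h(v):v\in C^1(\Omega),\ \|\nabla v\|_\infty\le1\}=\sup_{v\in\cV}h(v).
\]
By Kantorovich--Rubinstein duality and mollification, $\|\rho-\rho_0\|_{\dot H^{-1,1}}=\W_1(\rho,\rho_0)$.

\begin{proposition}[Strong convexity]\label{prop:comparison}
Let $\nu,\rho_0,\rho\in\cP$, and let $\varphi$ be a potential from $\rho_0$ to $\nu$. Then
\[
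\Gamma_\nu(\varphi,\rho)\ge\frac{\alpha(\nu)}2\,\|\rho-\rho_0\|_{\dot H^{-1,1}}^2.
\]
\end{proposition}

\begin{remark}[Choice of norm]
The following formal computation motivates the statement and is not used in its proof. The Hessian of $F_\nu$ at $\rho_0$ is dual to the quadratic form $v\mapsto\int\inp{\nabla v}{(\nabla^2\varphi)^{-1}\nabla v}\,d\rho_0$. At $\rho_0=\nu$ it is the square of the $\dot H^{-1,2}(\nu)$ norm that appears in \cite[Section 3.2]{GKNR}. Elsewhere the matrix $(\nabla^2\varphi)^{-1}$ has no pointwise bound, but the form is at most $\|\nabla v\|_\infty^2\int\Delta\varphi^*d\nu$. The last integral is controlled by the divergence theorem.
\end{remark}

\section{Limit distribution theory}\label{sec:limit}

\subsection{Preliminaries}

\subsubsection{Lipschitz continuity of the barycenter}
Strong convexity has the following deterministic consequences.

\begin{proposition}[Stability]\label{prop:stability}
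Let $\mu_P,\mu_Q$ be barycenters of laws $P,Q$. Then
\begin{equation}\label{eq:growth}
F_Q(\rho)-F_Q(\mu_Q)\ge\frac{\alpha(Q)}2\W_1^2(\rho,\mu_Q),\qquad\rho\in\cP.
\end{equation}
If $\alpha(P)+\alpha(Q)>0$, then
\begin{equation}\label{eq:TV}
\W_1(\mu_P,\mu_Q)\le\frac{4\|P-Q\|}{\alpha(P)+\alpha(Q)}
\qquad\text{and}\qquad
\W_1^2(\mu_P,\mu_Q)\le\frac{8\,\mathcal W_1(P,Q)}{\alpha(P)+\alpha(Q)}.
\end{equation}
\end{proposition}

\begin{proof}
Apply \eqref{eq:bregman} and Proposition \ref{prop:comparison} to the potentials of Lemma \ref{lem:dual}, and integrate against $Q$. The linear term is nonnegative because $\mu_Q$ is carried by the minimizers of $q-\int\varphi_\nu dQ$. This proves \eqref{eq:growth}. Adding \eqref{eq:growth} for $P$ and for $Q$ gives
\[
\frac{\alpha(P)+\alpha(Q)}2\W_1^2(\mu_P,\mu_Q)\le\int\big[F_\nu(\mu_Q)-F_\nu(\mu_P)\big]\,d(P-Q)(\nu).
\]
By \eqref{eq:lip}, the integrand is at most $2\W_1(\mu_P,\mu_Q)$ in absolute value and is $4$-Lipschitz in $\nu$.
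\end{proof}

By \eqref{eq:WpW1}, the barycenter is therefore H\"older continuous in $\W_2$, with exponent $1/2$ for total variation and $1/4$ for $\mathcal W_1$. The corresponding exponents in \cite{CDM24} are $1/5$ and $1/6$. The example of Section \ref{sec:failure} shows that $1/2$ is optimal.

\subsubsection{Reduction to finitely many weights}\label{sec:strat}
Let $N=\{a_1,a_2,\dots\}\subset\cP$ be the set of atoms of $P$, which may be finite or empty. Let $O_1,O_2,\dots$ be a base of the topology of $\cP$. Denote by $\cA_K$ the finite partition generated by $N$ and the sets $\{a_j\}$ and $O_j$ for $j\le K$, with $P$-null cells discarded. Let $\Pi_K$ be the conditional expectation given $\cA_K$ under $P$. By martingale convergence, $\Pi_Kf\to f$ in $L^2(P)$ for every square integrable $f$, including $f$ with values in a separable Banach space.

Let $\tilde\mu_{n,K}$ be a barycenter of the law
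\begin{equation}\label{eq:gn}
\sum_{A\in\cA_K}P_n(A)\,P(\,\cdot\mid A)=(1+g_{n,K})P,\qquad
g_{n,K}=\sum_{A\in\cA_K}\frac{P_n(A)-P(A)}{P(A)}\,1_A.
\end{equation}
For fixed $K$, this law is within $O_{\Prob}(n^{-1/2})$ of $P$ in total variation.

\begin{proposition}[Stratification]\label{prop:strat}
If $\alpha(P)>0$ and Assumption \ref{as:C} holds, then for every $\epsilon>0$,
\[
\lim_{K\to\infty}\limsup_{n\to\infty}\Prob\big(\sqrt n\,\W_1(\hat\mu_n,\tilde\mu_{n,K})>\epsilon\big)=0.
\]
\end{proposition}

\subsection{Rates of convergence}
We combine Proposition \ref{prop:stability} with the replace-one argument from learning theory \cite{BE02,SSSS10}.

\begin{proof}[Proof of Theorem \ref{thm:main}, Part (i)]
Let $\hat\mu_n^{(i)}$ be the estimator computed after replacing $\nu_i$ by an independent copy. Then $\E F_P(\hat\mu_n)=\E F_{\nu_i}(\hat\mu_n^{(i)})$, while $\E F_{P_n}(\hat\mu_n)\le\E F_{P_n}(\mu)=F_P(\mu)$. By \eqref{eq:lip},
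\[
\E F_P(\hat\mu_n)-F_P(\mu)\le\frac1n\sum_{i=1}^n\E\big[F_{\nu_i}(\hat\mu_n^{(i)})-F_{\nu_i}(\hat\mu_n)\big]\le\frac2n\sum_{i=1}^n\E\W_1(\hat\mu_n^{(i)},\hat\mu_n).
\]
Put $S_i=\sum_{j\ne i}\alpha(\nu_j)$. The two empirical laws differ by at most $2/n$ in $\|\cdot\|$, and each has $\alpha$-value at least $S_i/n$. Hence \eqref{eq:TV} gives
\[
\W_1(\hat\mu_n^{(i)},\hat\mu_n)\le\min\{2,4/S_i\}\le6/(1+S_i).
\]
Using independence, the bound $\alpha(\nu_i)\le1$, and exchangeability, with the convention $0/0=0$,
\[
\alpha\,\E\frac1{1+S_i}=\E\frac{\alpha(\nu_i)}{1+S_i}\le\E\frac{\alpha(\nu_i)}{\sum_j\alpha(\nu_j)}\le\frac1n.
\]
This proves the first bound. The second follows from \eqref{eq:growth}, and the third from \eqref{eq:WpW1} and Jensen's inequality.
\end{proof}

\subsection{Limit distributions at regular laws}
Proposition \ref{prop:strat} lets us apply the delta method in the finite-dimensional space $E_K$ of centered $\cA_K$-measurable functions.

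\begin{proof}[Proof of Theorem \ref{thm:main}, Part (ii)]
We may take $\|\nabla v\|_\infty\le1$. Suppose that $P$ is regular. The map $g\mapsto\mu_{(1+g)P}(v)$ on $E_K$ is Lipschitz near $0$ by \eqref{eq:TV}, and has the linear G\^ateaux derivative $g\mapsto P(\dot vg)$ at $0$. It is therefore Hadamard, equivalently Fr\'echet, differentiable there. Since $\sqrt n\,g_{n,K}=O_{\Prob}(1)$,
\[
\sqrt n(\tilde\mu_{n,K}-\mu)(v)=\sqrt n\,P(\dot v\,g_{n,K})+o_{\Prob}(1)=\sqrt n\,P_n(\Pi_K\dot v)+o_{\Prob}(1).
\]
Moreover, $\E|\sqrt n\,P_n(\dot v-\Pi_K\dot v)|^2=\|\dot v-\Pi_K\dot v\|_{L^2(P)}^2\to0$ as $K\to\infty$. Together with Proposition \ref{prop:strat}, this gives \eqref{eq:linear}.

For $s>1+d/2$, the restriction map $H^s(\R^d)\to C^1(\Omega)$ is compact, and so is its adjoint. Sets of measures that are bounded in $\dot H^{-1,1}$ are thus relatively compact in $H^{-s}(\R^d)$. By Part (i), $\sqrt n(\hat\mu_n-\mu)$ is tight in that space, and \eqref{eq:linear} identifies the limit.

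Conversely, assume \eqref{eq:linear}. Fix $g\in L_0^\infty(P)$ and $a\ne0$, and put $\theta(t)=\mu_{(1+tg)P}(v)$ and $t_n=a/\sqrt n$. Under sampling from $(1+t_ng)P$, Le Cam's third lemma \cite[Example 6.7 and Theorem 7.2]{vdV98} gives
\[
\sqrt n\big(\hat\mu_n(v)-\theta(0)\big)\dto N\big(aP(\dot vg),P(\dot v^2)\big).
\]
Under the same laws, Part (i) gives $n\E(\hat\mu_n(v)-\theta(t_n))^2\le24/\alpha^2+o(1)$. The sequence $\sqrt n(\theta(t_n)-\theta(0))$ is bounded by \eqref{eq:TV}. By Fatou's lemma, each of its limit points $c$ satisfies $(aP(\dot vg)-c)^2\le24/\alpha^2$. Thus
\[
\limsup_{n\to\infty}\Big|\frac{\theta(t_n)-\theta(0)}{t_n}-P(\dot vg)\Big|\le\frac{5}{\alpha|a|}.
\]
Since $\theta$ is Lipschitz near $0$ and $t_{n+1}/t_n\to1$, the same bound holds as $t\to0$ through all values with the sign of $a$. Letting $a\to\pm\infty$ proves \eqref{eq:regular}.
\end{proof}

\subsection{Almost every law is regular}
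The next result adapts arguments of Phelps \cite{Phe78} and of Ambrosio and Kirchheim \cite{AK00} on the differentiability of Lipschitz maps.

\begin{proposition}[Generic differentiability]\label{prop:generic}
Let $\alpha(P)>0$, and let $U$ be as in Theorem \ref{thm:main}. For almost every realization $u$, the law $Q=P^u$ is regular and satisfies
\begin{equation}\label{eq:metric}
\lim_{t\to0}\frac{\W_1(\mu_{(1+tg)Q},\mu_Q)}{|t|}=\sup_{v\in\cV}Q(\dot vg),\qquad g\in L_0^\infty(Q).
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}, Part (iii)]
Reweighting preserves Assumption \ref{as:C} and the positivity of $\alpha$. It thus suffices to prove \eqref{eq:W1limit} for a regular law $P$ that satisfies \eqref{eq:metric}.

Let $\mathbb B$ be the centered Gaussian process on $L^2(P)$ with covariance $\mathrm{Cov}_P$. Set
\[
G(v)=\mathbb B(\dot v),\qquad G_K(v)=\mathbb B(\Pi_K\dot v),\qquad\zeta=\sup_{\cV}G,\qquad\zeta_K=\sup_{\cV}G_K.
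\]
The map $g\mapsto\W_1(\mu_{(1+g)P},\mu)$ is Lipschitz near $0$, so \eqref{eq:metric} holds uniformly on bounded subsets of $E_K$. Also $\sqrt n\,g_{n,K}\dto\sum_A\mathbb B(1_A)1_A/P(A)$. Hence $\sqrt n\,\W_1(\tilde\mu_{n,K},\mu)\dto\zeta_K$.

Let $\mathcal G_K=\sigma(\mathbb B(1_A):A\in\cA_K)$. Then $G_K(v)=\E[G(v)\mid\mathcal G_K]\to G(v)$ almost surely, so $\zeta\le\liminf_K\zeta_K$. By Fatou's lemma, Proposition \ref{prop:strat}, and Part (i),
\[
\Prob(\zeta>x+1)\le\liminf_{K}\Prob(\zeta_K>x+1)\le24/(\alpha x)^2,\qquad x>0.
\]
Thus $\zeta$ is integrable, and $\zeta_K\le\E[\zeta\mid\mathcal G_K]\to\zeta$ almost surely. It follows that $\zeta_K\to\zeta$ almost surely. Proposition \ref{prop:strat} and \cite[Theorem 3.2]{Bil99} now give \eqref{eq:W1limit}.

If $P$ has finite support, the values of $U$ at the atoms form a nondegenerate Gaussian vector. The distribution of the weights of $P^U$ is then equivalent to Lebesgue measure on the simplex.
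\end{proof}

\begin{example}[A law that is not regular]\label{ex:kink}
Let $d=2$, $c=1/10$, $e=(1,0)$, and $e'=(c,\sqrt{1-c^2})$. Put
\[
R=\{x:\ 1/2\le\inp xe\le3/5,\ -c\le\inp x{e'}\le0\}.
\]
Give weights $\lambda_1,\lambda_2,\lambda_3$ close to $1/3$ to the uniform distributions on $R\cup(-R)$, $\{\pm e\}$, and $\{\pm e'\}$. By the multimarginal formulation \cite[Section 4]{AC11}, the barycenter is the distribution of $Z=\lambda_1X+\lambda_2se+\lambda_3s'e'$ under a coupling of $X$ and the uniform signs $s,s'$ that maximizes $\E|Z|^2$.

For $X\in R$, the pointwise maximizer is $s=1$ and $s'=\operatorname{sign}(\lambda_1\inp X{e'}+\lambda_2c)$. Both signs reverse on $-R$, so this choice has the required marginals. One checks that $ss'Z_1Z_2\ge1/10$. For a smooth $v$ equal to $1$ on $\{z_1z_2\le-1/10\}$ and to $0$ on $\{z_1z_2\ge1/10\}$, we get $\E v(Z)=(1-\lambda_2/\lambda_1)_+$. At equal weights, $\sqrt n(\hat\mu_n-\mu)(v)$ therefore converges to the positive part of a nondegenerate normal variable.
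\end{example}

\section{Failure of the central limit theorem in $\W_2$}\label{sec:failure}

In this section $d\ge2$, $r=1/(2d)$, and $\Sigma=\{x:r/3\le|x|\le2r/3\}$.

\begin{proposition}[Barycenters with a persistent gap]\label{prop:gap}
There are distinct $\tau_1,\dots,\tau_L\in\cP$ with $C^\infty$ and strictly positive densities on $\Omega$, and a closed convex subset $\Lambda$ of the probability simplex in $\R^L$ with nonempty interior in the simplex, such that the barycenter $\mu_\lambda$ of $\sum_l\lambda_l\delta_{\tau_l}$ has the following properties.
\begin{enumerate}[(i)]
\item $\mu_\lambda(\Sigma)=0$ for every $\lambda\in\Lambda$.
\item The function $M(\lambda)=\mu_\lambda(B_{r/3})$ is Lipschitz and not constant on $\Lambda$.
\end{enumerate}
\end{proposition}

The construction begins with measures carried by line segments. Their potentials are functions of one linear coordinate, and we arrange that $q$ minus their average is a multiple of $|x|^2(r^2-|x|^2)^2$. Convexity determines such potentials inside $B_r$ from their values on the sphere. As a result, the gap between the origin and the sphere survives every small perturbation of the measures, including Gaussian smoothing.

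\begin{proof}[Proof of Theorem \ref{thm:main}, Part (iv)]
For $\lambda,\lambda'\in\Lambda$, any coupling of $\mu_\lambda$ and $\mu_{\lambda'}$ moves mass at least $|M(\lambda)-M(\lambda')|$ across $\Sigma$. Hence
\begin{equation}\label{eq:cross}
\W_p^p(\mu_\lambda,\mu_{\lambda'})\ge(r/3)^p\,|M(\lambda)-M(\lambda')|.
\end{equation}
As $M$ is Lipschitz and not constant, it has a nonzero differential on a set of interior points of $\Lambda$ of positive measure. Fix such a point $\lambda$ and let $P=\sum_l\lambda_l\delta_{\tau_l}$.

Then $\hat\mu_n=\mu_{\hat\lambda}$, where $\hat\lambda$ is the vector of sample frequencies, and $\Prob(\hat\lambda\in\Lambda)\to1$. The multinomial covariance is nondegenerate on the tangent space of the simplex. By the delta method, $\sqrt n(M(\hat\lambda)-M(\lambda))$ has a nondegenerate normal limit. The claim follows from \eqref{eq:cross}.
\end{proof}

The same family is equally hard for every estimator, even one that knows $\tau_1,\dots,\tau_L$.

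\begin{corollary}[Minimax rate]\label{cor:minimax}
For $d\ge2$ and $1\le p<\infty$,
\[
\inf_{\check\mu_n}\sup_{\lambda\in\Lambda}\E_\lambda\W_p(\check\mu_n,\mu_\lambda)\asymp n^{-1/(2p)}\qquad\text{as }n\to\infty,
\]
where the infimum is over all estimators based on $\nu_1,\dots,\nu_n$.
\end{corollary}

\begin{proof}
The upper bound is Theorem \ref{thm:main} (i). For the lower bound, take $\lambda$ as above and $\lambda'=\lambda+h/\sqrt n$, where $h$ is a tangent direction in which $M$ has nonzero derivative. The $\chi^2$-divergence between the two sample distributions is at most $\exp(\sum_lh_l^2/\lambda_l)-1$, so their total variation distance stays bounded away from its maximal value. By \eqref{eq:cross}, $\W_p(\mu_\lambda,\mu_{\lambda'})\ge c\,n^{-1/(2p)}$ for some $c>0$ and all large $n$. Le Cam's two-point bound finishes the proof.
\end{proof}

By \eqref{eq:growth} and the case $p=1$, the order $n^{-1}$ of the excess risk is also optimal.

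\section{Remaining proofs}\label{sec:proofs}

\subsection{Proof of Proposition \ref{prop:comparison}}
We replace the maximum in $\varphi^*$ by a soft maximum. This regularization is used in \cite{Del22} to bound the second derivative of the dual functional from below, whereas we need a bound from above. The integral bound on the Laplacian of a Lipschitz convex function also underlies \cite{CDM25}.

Assume $\alpha(\nu)>0$, as otherwise there is nothing to prove. Fix $v\in\cV$ and put $k(t)=\nu\big((\varphi+tv)^*\big)$.

\smallskip
\underline{Step 1}. We show that $k(t)-t^2/(2\alpha(\nu))$ is concave. For $\epsilon>0$, define the smooth function
\[
H_\epsilon(y,t)=\epsilon\log\int_\Omega\exp\Big(\frac{\inp xy-\varphi(x)-tv(x)}\epsilon\Big)\,dx.
\]
Let $X,X'$ be independent with density proportional to the integrand. Then $\nabla_yH_\epsilon=\E X\in\Omega$. Since $v$ is $1$-Lipschitz,
\[
0\le\partial_t^2H_\epsilon=\frac{\E(v(X)-v(X'))^2}{2\epsilon}\le\frac{\E|X-X'|^2}{2\epsilon}=\Delta_yH_\epsilon.
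\]
The sphere $\partial\Omega$ has area $d|\Omega|$, so the divergence theorem yields
\[
\frac{d^2}{dt^2}\int H_\epsilon(y,t)\,d\nu(y)\le\Big\|\frac{d\nu}{dx}\Big\|_\infty\int_\Omega\Delta_yH_\epsilon\,dy\le\Big\|\frac{d\nu}{dx}\Big\|_\infty d\,|\Omega|=\frac1{\alpha(\nu)}.
\]
As $\epsilon\downarrow0$, $H_\epsilon(\cdot,t)\to(\varphi+tv)^*$ pointwise and boundedly on $\Omega$. Concavity passes to the limit.

\smallskip
\underline{Step 2}. Let $m(t)=k(t)-k(0)+t\rho_0(v)$. Since $\varphi$ is a potential from $\rho_0$ to $\nu$, we have $m\ge0=m(0)$. By Step 1, there is $c\in\R$ with $m(t)\le ct+t^2/(2\alpha(\nu))$ for all $t$, and $m\ge0$ forces $c=0$. Testing \eqref{eq:duality} with $\varphi+tv$ gives
\[
\sC(\rho,\nu)\le\rho(\varphi)+t\rho(v)+k(t)\le\rho(\varphi)+\nu(\varphi^*)+t(\rho-\rho_0)(v)+\frac{t^2}{2\alpha(\nu)}.
\]
The choice $t=-\alpha(\nu)(\rho-\rho_0)(v)$ yields $\Gamma_\nu(\varphi,\rho)\ge\frac12\alpha(\nu)[(\rho-\rho_0)(v)]^2$. Take the supremum over $v$. \qed

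\subsection{Proof of Proposition \ref{prop:strat}}
We use the bracketing maximal inequality \cite[Lemma 3.4.2]{vdVW96}. If every $f$ in a class $\cF$ satisfies $Q(f^2)<\delta^2$ and $|f|\le2$, and $Q_n$ is the empirical measure of $n$ independent draws from $Q$, then
\begin{equation}\label{eq:maximal}
\sqrt n\,\E\sup_{f\in\cF}|(Q_n-Q)(f)|\le CJ\Big(1+\frac{2J}{\delta^2\sqrt n}\Big),\quad
J=\int_0^\delta\sqrt{1+\log N_{[\,]}(u,\cF,L^2(Q))}\,du.
\end{equation}
In this proof, $C$ denotes constants that depend only on $d$.

For fixed $K$, list the cells of $\cA_K$ as $A_1,\dots,A_L$, and put $\lambda^0=(P(A_l))_l$ and $\hat\lambda=(P_n(A_l))_l$. For a probability vector $\lambda$ with positive entries, let $Q_\lambda=\sum_l\lambda_lP(\,\cdot\mid A_l)$. This law is equivalent to $P$, and $\Pi_K$ is also the conditional expectation under $Q_\lambda$. Let $\varphi^\lambda$ and $\varphi$ be families given by Lemma \ref{lem:dual} for $Q_\lambda$ and $P$, respectively.

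\smallskip
\underline{Step 1}. We show that the potentials vary little within cells. Set
\[
\omega(\lambda)=\int\|\varphi^\lambda-\Pi_K\varphi^\lambda\|_{C(B_3)}\,dQ_\lambda.
\]
The integrand is at most $6$, and it vanishes at $a_1,\dots,a_K$. Along any sequence $\lambda\to\lambda^0$, we have $\mu_{Q_\lambda}\to\mu$ by \eqref{eq:TV}. Assumption \ref{as:C} and Lemma \ref{lem:reduced} (ii) then give $\varphi_\nu^\lambda\to\varphi_\nu$ in $C(B_3)$ for $P$-almost every $\nu\notin N$. Each cell lies either in $N$ or in its complement. By dominated convergence,
\[
\limsup_{\lambda\to\lambda^0}\omega(\lambda)\le\omega_K:=6P(N\setminus\{a_1,\dots,a_K\})+\int\|\varphi-\Pi_K\varphi\|_{C(B_3)}\,dP,
\]
and $\omega_K\to0$ as $K\to\infty$.

Fix $\eta\in(0,1)$ and any $K$ with $\omega_K<\eta^2$. Let $\mathcal E_n$ be the event that $\hat\lambda$ has positive entries and $\omega(\hat\lambda)\le\eta^2$. Then $\Prob(\mathcal E_n)\to1$. In Steps 2--4 we condition on the cells containing $\nu_1,\dots,\nu_n$ and assume that $\mathcal E_n$ holds. Thus $Q=Q_{\hat\lambda}$, $\tilde\mu=\tilde\mu_{n,K}$, and $\psi=\varphi^{\hat\lambda}$ are fixed.

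\smallskip
\underline{Step 2}. We bound the error by an empirical process. For $x\in\supp\tilde\mu$, $|e|=1$, and $0<t\le2$, define
\[
D_{x,e,t}(\nu)=\frac{\psi_\nu(x+te)-\psi_\nu(x)}t\in[-1,1].
\]
Let $\cF$ consist of the functions $D_{x,e,t}-\Pi_KD_{x,e,t}$. They depend continuously on $(x,e,t)$, so suprema over $\cF$ reduce to countable suprema. Since $P_n$ and $Q$ agree on $\cA_K$, we have $(P_n-Q)(D)=P_n(D-\Pi_KD)$.

Let $Z=\int\psi_\nu\,d(P_n-Q)(\nu)$. Almost surely, each $\psi_{\nu_i}$ is a potential from $\tilde\mu$ to $\nu_i$. By \eqref{eq:bregman} and Proposition \ref{prop:comparison},
\[
0\ge F_{P_n}(\hat\mu_n)-F_{P_n}(\tilde\mu)\ge(\hat\mu_n-\tilde\mu)\Big(q-\int\psi_\nu\,dQ\Big)-(\hat\mu_n-\tilde\mu)(Z)+\frac{\alpha(P_n)}2\W_1^2(\hat\mu_n,\tilde\mu).
\]
The first term on the right is nonnegative by Lemma \ref{lem:dual}. For $x\in\supp\tilde\mu$ and $z\in\Omega$, we have $Z(z)-Z(x)\le|z-x|\sup_{\cF}|P_n(f)|$. Integrating against a $\W_1$-optimal coupling, we obtain
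\begin{equation}\label{eq:basic}
\alpha(P_n)\,\W_1(\hat\mu_n,\tilde\mu)\le2\sup_{f\in\cF}|P_n(f)|.
\end{equation}

\smallskip
\underline{Step 3}. We bound the bracketing numbers and variances of $\cF$. Let $0<\ell\le1$. Each $x\in\supp\tilde\mu$ minimizes $q-\int\psi_\nu dQ$, and $q(x+\ell e)+q(x-\ell e)-2q(x)=\ell^2$. Together with the convexity of $\psi_\nu$, this gives
\begin{equation}\label{eq:sandwich}
-D_{x,-e,\ell}\le D_{x,e,t}\le D_{x,e,\ell}\quad(0<t\le\ell),\qquad Q\big(D_{x,e,\ell}+D_{x,-e,\ell}\big)\le\ell.
\end{equation}
For $t,t'\ge\ell$, the Lipschitz property of $\psi_\nu$ gives
\[
|D_{x,e,t}-D_{x',e',t'}|\le2|x-x'|/\ell+|e-e'|+2|t-t'|/\ell.
\]
Take $\ell^2$-nets inside $\supp\tilde\mu$, the unit sphere, and $[\ell,2]$. Every $D_{x,e,t}$ then lies in a bracket of one of the forms
\[
[D_{x',e',t'}-5\ell,\ D_{x',e',t'}+5\ell],\qquad[-D_{x',-e',\ell}-5\ell,\ D_{x',e',\ell}+5\ell],
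\]
with $x',e',t'$ in the nets. There are at most $C\ell^{-4d}$ such brackets, each of $L^1(Q)$-size at most $11\ell$. After truncation to $[-1,1]$, their $L^2(Q)$-size is at most $\sqrt{22\ell}$. A bracket $[f_-,f_+]$ for $D$ yields the bracket $[f_--\Pi_Kf_+,\,f_+-\Pi_Kf_-]$ for $D-\Pi_KD$, of at most twice the size. Therefore
\begin{equation}\label{eq:entropy}
N_{[\,]}(u,\cF,L^2(Q))\le(C/u)^{8d},\qquad0<u\le3.
\end{equation}

If $t\ge\eta$, then $Q(|D_{x,e,t}-\Pi_KD_{x,e,t}|)\le2\omega(\hat\lambda)/\eta\le2\eta$. If $t<\eta$, then $Q(|D_{x,e,t}-D_{x,e,\eta}|)\le\eta$ by \eqref{eq:sandwich}. Hence every $f\in\cF$ satisfies $Q(|f|)\le4\eta$. Since $|f|\le2$, it also satisfies $Q(f^2)\le8\eta$.

\smallskip
\underline{Step 4}. We compare the conditioned sample with an independent sample from $Q$. Put $n_l=n\hat\lambda_l$. Let $\nu_{l,i}\sim P(\,\cdot\mid A_l)$, $i\ge1$, be independent, and set $\xi_{l,i}=(f(\nu_{l,i}))_{f\in\cF}$. These processes are centered. The conditional distribution of $(nP_n(f))_f$ is that of $\sum_l\sum_{i\le n_l}\xi_{l,i}$. If $(m_l)$ is an independent multinomial vector with parameters $n$ and $\hat\lambda$, then $\sum_l\sum_{i\le m_l}\xi_{l,i}$ is distributed as $(nQ_n(f))_f$.

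A binomial variable with integer mean has that mean as its median \cite{KB80}. Thus $p_{l,i}:=\Prob(m_l\ge i)\ge1/2$ for $i\le n_l$. Take independent Bernoulli variables $b_{l,i}$ with mean $1/(2p_{l,i})$ for $i\le n_l$, and put $b_{l,i}=0$ otherwise. By Jensen's inequality, deleting independent centered summands does not increase an expected norm. A second use of Jensen's inequality, over $m$ and $b$, gives
\[
\E\Big\|\sum_l\sum_{i\le m_l}\xi_{l,i}\Big\|_\infty\ge\E\Big\|\sum_l\sum_{i\le m_l}b_{l,i}\xi_{l,i}\Big\|_\infty\ge\frac12\E\Big\|\sum_l\sum_{i\le n_l}\xi_{l,i}\Big\|_\infty.
\]

Now apply \eqref{eq:maximal} with $\delta=3\sqrt\eta$, using \eqref{eq:entropy}. On $\mathcal E_n$, the conditional expectation of $\sqrt n\sup_{\cF}|P_n(f)|$ is at most $C\sqrt{\eta\log(2/\eta)}$ for all $n$ beyond a threshold that depends only on $\eta$ and $d$. Since $\alpha(P_n)\to\alpha(P)$ in probability, \eqref{eq:basic} and Markov's inequality give
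\[
\limsup_{n\to\infty}\Prob\big(\sqrt n\,\W_1(\hat\mu_n,\tilde\mu_{n,K})>\epsilon\big)\le\frac{C\sqrt{\eta\log(2/\eta)}}{\epsilon\,\alpha(P)}
\]
for all large $K$. As $\eta$ is arbitrary, the proposition follows. \qed

\subsection{Proof of Proposition \ref{prop:generic}}
Write $U=\sum_j\xi_ju_j$, where the $\xi_j$ are independent standard normal variables and the $u_j$ have dense span in $C(\cP)$ \cite[Theorems 3.5.1 and 3.6.1]{Bog98}. Abbreviate $\mu^u=\mu_{P^u}$. We have $\alpha(P^u)\ge e^{-2\|u\|_\infty}\alpha(P)$, so \eqref{eq:TV} shows that $u\mapsto\mu^u$ is locally Lipschitz from $C(\cP)$ to $(\cP,\W_1)$.

Condition on $(\xi_j)_{j>m}$ and apply Rademacher's theorem in $(\xi_1,\dots,\xi_m)$, for each $m$ and each $v\in\cV$. For almost every $u$, the derivative
\[
\Lambda_v(g)=\frac d{dt}\mu^{u+tg}(v)\Big|_{t=0}
\]
then exists for all $v\in\cV$ and all $g$ in the span of the $u_j$, and is linear in $g$.

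Next fix a rational combination $g$ of the $u_j$ and any $u$. The function $h(t)=\sup_{v\in\cV}|\frac d{dt}\mu^{u+tg}(v)|$ is defined almost everywhere and is locally bounded. For $s<t$, we have $\W_1(\mu^{u+sg},\mu^{u+tg})\le\int_s^th$. At almost every $t$, Lebesgue's differentiation theorem therefore gives
\[
\limsup_{s\to t}\frac{\W_1(\mu^{u+sg},\mu^{u+tg})}{|s-t|}\le h(t).
\]
Testing against each $v$ shows that the lower limit is at least $h(t)$. By Fubini's theorem in finitely many $\xi_j$, for almost every $u$ and all rational combinations $g$,
\begin{equation}\label{eq:md}
\lim_{t\to0}|t|^{-1}\W_1(\mu^{u+tg},\mu^u)=\sup_{v\in\cV}\Lambda_v(g).
\end{equation}

Fix $u$ with both properties, and put $Q=P^u$ and $\bar g=g-Q(g)$. Since $\|P^{u+tg}-(1+t\bar g)Q\|=O(t^2)$, both limits are unchanged if $P^{u+tg}$ is replaced by $(1+t\bar g)Q$. By \eqref{eq:TV}, for $g,g'\in L_0^\infty(Q)$,
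\[
\limsup_{t\to0}|t|^{-1}\big\|\mu_{(1+tg)Q}-\mu_{(1+tg')Q}\big\|_{\dot H^{-1,1}}\le\frac2{\alpha(Q)}\|g-g'\|_{L^1(Q)}.
\]
The centered rational combinations are $L^1(Q)$-dense in $L_0^\infty(Q)$, and multiples of elements of $\cV$ are dense in $C^1(\Omega)$. Hence the derivative in \eqref{eq:regular} exists at $Q$ for all $v$ and $g$, and is linear and $L^1(Q)$-continuous in $g$. It is therefore represented by a centered $\dot v\in L^\infty(Q)$, so $Q$ is regular. The same approximation extends \eqref{eq:md} to \eqref{eq:metric}. \qed

\subsection{Proof of Proposition \ref{prop:gap}}

\subsubsection{A model with one-dimensional atoms}
For $k=1,2,3$, the average of $\inp xe^{2k}$ over unit vectors $e$ equals $c_k|x|^{2k}$, where $c_k>0$ and $c_1=1/d$. Carath\'eodory's theorem, applied in a finite-dimensional space of polynomials, provides pairwise nonparallel unit vectors $e_1,\dots,e_I$ and positive weights $w_i$ with sum $1$ such that
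\begin{equation}\label{eq:design}
\sum_{i=1}^Iw_i\inp x{e_i}^{2k}=c_k|x|^{2k},\qquad x\in\R^d,\quad k=1,2,3.
\end{equation}
For $d=2$, the four directions with angles $0,\pi/4,\pi/2,3\pi/4$ and equal weights will do. Define
\[
\phi(t)=\frac d2t^2-\varepsilon\Big(\frac{r^4t^2}{c_1}-\frac{2r^2t^4}{c_2}+\frac{t^6}{c_3}\Big),\qquad\psi_i(x)=\phi(\inp x{e_i}),
\]
with $\varepsilon>0$ so small that $0<\phi''<2d$ on $[-1,1]$. Each $\psi_i$ is convex on $\Omega$, and $|\nabla\psi_i|<1$ on $B_r$. By \eqref{eq:design},
\begin{equation}\label{eq:Phi}
q-\sum_iw_i\psi_i=\Phi,\qquad\text{where}\quad\Phi(x)=\varepsilon|x|^2(r^2-|x|^2)^2.
\end{equation}
Let $\sigma_r$ be the uniform distribution on $\partial B_r$. For $0<m<1$, set
\[
\beta_m=m\delta_0+(1-m)\sigma_r,\qquad\tau_i^m=(\nabla\psi_i)_\#\beta_m\in\cP,\qquad Q^m=\sum_iw_i\delta_{\tau_i^m}.
\]
By convexity, $\psi_i(x)+\psi_i^*(\nabla\psi_i(x))=\inp x{\nabla\psi_i(x)}$ on $B_r$. Hence the coupling $(\mathrm{id},\nabla\psi_i)_\#\beta_m$ is optimal, and $\psi_i$ is a potential from $\beta_m$ to $\tau_i^m$.

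\begin{lemma}[Rigidity]\label{lem:rigid}
Let $0<m<1$.
\begin{enumerate}[(i)]
\item The measure $\beta_m$ is a barycenter of $Q^m$. Every barycenter of $Q^m$ is carried by $\{0\}\cup\partial B_r$ and gives mass $m$ to the origin.
\item If a convex function $\varphi$ is a potential from $\beta_m$ to $\tau_i^m$, then $\varphi-\psi_i$ is constant on $B_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
\underline{Part (i)}. By \eqref{eq:bregman}, \eqref{eq:Phi}, and $\beta_m(\Phi)=0$,
\[
F_{Q^m}(\rho)-F_{Q^m}(\beta_m)=\rho(\Phi)+\sum_iw_i\Gamma_{\tau_i^m}(\psi_i,\rho)\ge0.
\]
So $\beta_m$ is a barycenter. If $\rho$ is another one, then it is carried by $\{\Phi=0\}=\{0\}\cup\partial B_r$, and each $\psi_i$ is a potential from $\rho$ to $\tau_i^m$. As $\supp\rho$ lies in the interior of $\Omega$, \eqref{eq:slack} gives $(\nabla\psi_i)_\#\rho=\tau_i^m$. Since $\phi'$ is injective on $[-1,1]$, the variable $\inp x{e_i}$ has the same distribution under $\rho$ and $\beta_m$. Then \eqref{eq:design} yields $\rho(q)=\beta_m(q)$, which forces $\rho(\{0\})=m$.

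\underline{Part (ii)}. Applying \eqref{eq:slack} to the optimal coupling above gives
\begin{equation}\label{eq:subgrad}
\varphi(z)\ge\varphi(x)+\inp{\nabla\psi_i(x)}{z-x},\qquad x\in\partial B_r,\ z\in\Omega.
\end{equation}
Put $\Delta=\varphi-\psi_i$. Since $\phi''<2d$, \eqref{eq:subgrad} implies $\Delta(z)-\Delta(x)\ge-d|z-x|^2$. Exchanging $x$ and $z$, we get $|\Delta(z)-\Delta(x)|\le d|z-x|^2$ on $\partial B_r$. As $d\ge2$, any two points of the sphere are joined by a circular arc, so $\Delta$ equals a constant $\gamma$ there.

Every $z$ with $|z|<r$ lies on a chord $[x,x']$ of the sphere that is orthogonal to $e_i$. The function $\psi_i$ is constant on this chord, so convexity gives $\varphi(z)\le\psi_i(z)+\gamma$. Since $\nabla\psi_i(x)$ is parallel to $e_i$, \eqref{eq:subgrad} gives $\varphi(z)\ge\varphi(x)=\psi_i(z)+\gamma$.
\end{proof}

\subsubsection{Persistence of the gap}
We now split each atom of $Q^{1/2}$ in two and perturb both parts.

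\begin{lemma}\label{lem:persist}
There is $\delta>0$ with the following property. Let $Q=\sum_{i=1}^I\sum_{j=0}^1\lambda_{ij}\delta_{\tau_{ij}}$ be a law with
\[
|\lambda_{i0}+\lambda_{i1}-w_i|\le\delta\quad\text{and}\quad\W_1(\tau_{ij},\tau_i^{1/2})\le\delta\qquad\text{for all }i,j.
\]
Then the support of every barycenter of $Q$ is disjoint from $\Sigma$.
\end{lemma}

\begin{proof}
Suppose not. Then there are laws $Q_k$ of this form with $\delta=1/k$, barycenters $\rho_k$, and points $x_k\in\Sigma\cap\supp\rho_k$. Let $\varphi_{ij}^k$ be the reduced potentials from Lemma \ref{lem:dual}, with an arbitrary reduced potential for any $\tau_{ij}^k$ that carries no $Q_k$-mass. The function $\Psi_k=q-\sum_{i,j}\lambda_{ij}^k\varphi_{ij}^k$ satisfies $\Psi_k(x_k)=\rho_k(\Psi_k)=\min_\Omega\Psi_k$.

Along a subsequence, $\rho_k\to\rho$, $x_k\to x_*\in\Sigma$, $\lambda_{ij}^k\to\lambda_{ij}$, and $\varphi_{ij}^k\to\varphi_{ij}$ uniformly on $\Omega$. By continuity of the duality gap, each $\varphi_{ij}$ is a convex potential from $\rho$ to $\tau_i^{1/2}$. So is the convex combination $\varphi_i=\sum_j\lambda_{ij}\varphi_{ij}/w_i$. The function $\Psi=q-\sum_iw_i\varphi_i$ satisfies
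\begin{equation}\label{eq:min}
\Psi(x_*)=\rho(\Psi)=\min_\Omega\Psi.
\end{equation}
By Lemma \ref{lem:rigid} (i) and \eqref{eq:bregman},
\[
0\ge F_{Q^{1/2}}(\beta_{1/2})-F_{Q^{1/2}}(\rho)=(\beta_{1/2}-\rho)(\Psi)+\sum_iw_i\Gamma_{\tau_i^{1/2}}(\varphi_i,\beta_{1/2}).
\]
All terms on the right are nonnegative, so they vanish. Thus $\varphi_i$ is a potential from $\beta_{1/2}$ to $\tau_i^{1/2}$. Lemma \ref{lem:rigid} (ii) and \eqref{eq:Phi} show that $\Psi-\Phi$ is constant on $B_r$. Then $\Psi(x_*)-\Psi(0)=\Phi(x_*)>0$, which contradicts \eqref{eq:min}.
\end{proof}

\subsubsection{Smoothing}
Choose $m_0\ne m_1$ so close to $1/2$ that $\W_1(\tau_i^{m_j},\tau_i^{1/2})\le\delta/2$ for all $i,j$. Let $\tau_{ij}$ be the normalized restriction to $\Omega$ of $\tau_i^{m_j}*N(0,h^2I_d)$. Its density is $C^\infty$ and strictly positive on $\Omega$, and $\tau_{ij}\to\tau_i^{m_j}$ as $h\downarrow0$. The limits are distinct, because $\tau_i^m$ spans the line $\R e_i$ and has mass $m$ at the origin. For small $h$, the $\tau_{ij}$ are therefore distinct and satisfy the hypothesis of Lemma \ref{lem:persist}. These are the $L=2I$ measures of the proposition.

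Let $\Lambda$ be the set of probability vectors with $|\lambda_{i0}+\lambda_{i1}-w_i|\le\delta$ for all $i$. It is closed and convex, and the vector $\lambda_{ij}=w_i/2$ is an interior point. Lemma \ref{lem:persist} gives Part (i).

Take a Lipschitz function $\chi$ equal to $1$ on $B_{r/3}$ and to $0$ outside $B_{2r/3}$. Then $M(\lambda)=\mu_\lambda(\chi)$ on $\Lambda$, so $M$ is Lipschitz by \eqref{eq:TV}. For $j=0,1$, let $\lambda^{(j)}\in\Lambda$ give weight $w_i$ to $\tau_{ij}$ for every $i$. By \eqref{eq:lip}, every limit point of $\mu_{\lambda^{(j)}}$ as $h\downarrow0$ is a barycenter of $Q^{m_j}$. Lemma \ref{lem:rigid} (i) then gives $M(\lambda^{(j)})\to m_j$. Hence $M(\lambda^{(0)})\ne M(\lambda^{(1)})$ for small $h$, which proves Part (ii). \qed

\section{Concluding remarks}\label{sec:conclusion}

In dimension $d\ge2$, the fluctuations of an empirical barycenter can include transfers of mass between separate parts of its support. No vector field in $L^2(\mu)$ describes such a transfer, and this is why \eqref{eq:AC} fails. The endpoint dual Sobolev norm charges displacements and transfers at the same order, and in that norm the rate is $n^{-1/2}$ whenever bounded densities occur with positive probability.

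Several questions remain. We have proved regularity for almost every reweighting, but we do not know whether every law carried by smooth positive densities is regular. We also do not know whether Assumption \ref{as:C} can be removed, or whether the process $\sqrt n(\hat\mu_n-\mu)$ converges in $\dot H^{-1,1}$ itself. Our arguments use bounded supports throughout. Finally, the counterexample does not address whether a shape constraint on the observations, such as log-concavity, restores the rate $n^{-1/2}$ in $\W_2$.

\appendix
\section{Additional proofs}

\subsection{Proof of Lemma \ref{lem:reduced}}
\underline{Part (i)}. The definition of $\varphi^*$ gives $\varphi^\circ\le\varphi$ on $\Omega$, and hence $(\varphi^\circ)^*\ge\varphi^*$. The definition of $\varphi^\circ$ gives $(\varphi^\circ)^*\le\varphi^*$ on $\supp\nu$. The two conjugates thus agree on $\supp\nu$, so $(\varphi^\circ)^\circ=\varphi^\circ$. Minimality of $\varphi$ in \eqref{eq:duality} forces $\rho(\varphi^\circ)=\rho(\varphi)$. Therefore $\varphi^\circ$ is a potential and agrees with $\varphi$ on $\supp\rho$. Subtracting $\varphi^\circ(0)$ gives a reduced potential.

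\underline{Part (ii)}. Let $\varphi_1,\varphi_2$ be reduced potentials, and let $\pi$ be an optimal coupling. By compactness, for each $y\in\supp\nu$ there is $x$ with $(x,y)\in\supp\pi$. By \eqref{eq:slack}, $x$ is a subgradient at $y$ of both Lipschitz convex functions $\varphi_1^*$ and $\varphi_2^*$. Their gradients thus agree Lebesgue almost everywhere on $\supp\nu$. It follows that $\varphi_1^*-\varphi_2^*$ is constant on the connected open set, and hence on its closure. Then $\varphi_1-\varphi_2=\varphi_1^\circ-\varphi_2^\circ$ is constant, and it vanishes at $0$.

If $\rho_k\to\rho$, the corresponding reduced potentials are relatively compact by the Arzel\`a--Ascoli theorem. Every limit point is a reduced potential from $\rho$ to $\nu$, so uniqueness gives convergence. \qed

\subsection{Proof of Lemma \ref{lem:dual}}
Let $\mathcal K$ be the set of convex $1$-Lipschitz functions on $\Omega$ that vanish at $0$. It is convex and compact in $C(\Omega)$, so the uniform and $L^2$ topologies agree on it. The Borel maps $\varphi:\cP\to\mathcal K$ form a closed, bounded, convex subset $\mathcal S$ of the Hilbert space $L^2(Q;L^2(\Omega))$. Thus $\mathcal S$ is weakly compact. On $\mathcal S\times\cP$, define
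\[
\mathcal L(\varphi,\rho)=\int\big[\rho(\varphi_\nu-q)+\nu(\varphi_\nu^*-q)\big]\,dQ(\nu)=\int\Gamma_\nu(\varphi_\nu,\rho)\,dQ(\nu)-F_Q(\rho).
\]
This function is affine and continuous in $\rho$. It is convex and norm continuous in $\varphi$, hence weakly lower semicontinuous.

By Lemma \ref{lem:reduced}, $\mathcal K$ contains a potential for every pair of measures. Selecting approximate potentials from a countable dense subset of $\mathcal K$ shows that $\inf_\varphi\mathcal L(\varphi,\rho)=-F_Q(\rho)$. Sion's minimax theorem \cite{Sio58} now provides $\varphi\in\mathcal S$ with
\[
\max_\rho\mathcal L(\varphi,\rho)=-F_Q(\mu_Q)\le\mathcal L(\varphi,\mu_Q).
\]
Equality must hold. Hence $\varphi_\nu$ is a potential from $\mu_Q$ to $\nu$ for $Q$-almost every $\nu$, and $\supp\mu_Q$ consists of minimizers of $q-\int\varphi_\nu dQ$ over $\Omega$.

Replace $\varphi_\nu$ by $\varphi_\nu^\circ-\varphi_\nu^\circ(0)$. By Lemma \ref{lem:reduced} (i), both properties persist. The new family is Borel because
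\[
\varphi_\nu^\circ(x)=\lim_{k\to\infty}\frac1k\log\int e^{k(\inp xy-\varphi_\nu^*(y))}\,d\nu(y).
\]
Finally, $\int\varphi_\nu dQ$ is $1$-Lipschitz, so $q-\int\varphi_\nu dQ$ is radially nondecreasing outside $\Omega$. Its minimum over $\Omega$ is therefore its minimum over $\R^d$. \qed

\end{document}
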